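\documentclass[11pt]{amsart}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\eps}{\varepsilon}

\title{Interior \(C^{2,\alpha}\) Regularity for General Quadratic Hessian Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all constant coefficient quadratic equations \(Q(D^2u)=f>0\) of G\aa rding type that have interior \(C^{2,\alpha}\) regularity: they are those for which \(Q\) is positive on every nonnegative matrix of rank two.
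Neither rotation invariance nor divergence structure is assumed.
For a G\aa rding operator of any degree \(N\), we also prove that solutions in the critical little H\"older class \(c^{1,1-2/N}\) are \(C^{2,\alpha}\).
The proofs use a barrier argument in the scale of a resolvent average, together with a reduction to one variable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions to
\begin{equation}
 P(D^2u)=f>0,
\label{eq:main}
\end{equation}
where \(P\) is a homogeneous polynomial of degree \(N\ge2\) on \(\Sym(n)\).
Let \(\Gamma\) be the component of \(\{P>0\}\) containing \(I\).
We call \(P\) a \emph{G\aa rding operator} if \(P(I)>0\), the polynomial \(s\mapsto P(A-sI)\) has only real roots for every \(A\), the cone \(\Gamma\) contains all positive definite matrices, and \(DP(I)\) is positive definite.
The last requirement only excludes equations that contain no derivative in some direction.
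When \(N=2\), the first two requirements say that the quadratic form has exactly one positive square and is positive at \(I\).

A continuous function \(u\) is a \emph{viscosity solution} of \eqref{eq:main} if the following holds for \(C^2\) functions \(\phi\).
If \(\phi\) touches \(u\) from above at \(x\), then \(D^2\phi(x)\in\overline\Gamma\) and \(P(D^2\phi(x))\ge f(x)\).
If \(\phi\) touches \(u\) from below at \(x\) and \(D^2\phi(x)\in\Gamma\), then \(P(D^2\phi(x))\le f(x)\).

\begin{theorem}\label{thm:quadratic}
Let \(n\ge2\), \(0<\alpha<1\), and let \(Q\) be a G\aa rding operator of degree two.
The following are equivalent.
\begin{enumerate}
\item[(a)] \(Q(A)>0\) for every nonnegative matrix \(A\) of rank two.
\item[(b)] If \(f\in C^\alpha(B_2)\) and \(f\ge f_0>0\), then every bounded viscosity solution of \(Q(D^2u)=f\) in \(B_2\) belongs to \(C^{2,\alpha}_{\rm loc}(B_2)\), and
\begin{equation}
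 \norm u_{C^{2,\alpha}(B_{1/2})}
 \le C\bigl(n,Q,\alpha,f_0,\norm f_{C^\alpha(B_2)},\norm u_{L^\infty(B_2)}\bigr).
\label{eq:estimate}
\end{equation}
\item[(c)] Every viscosity solution of \(Q(D^2u)=1\) in \(B_2\) is differentiable.
\end{enumerate}
\end{theorem}

The second theorem needs no rank condition and holds in every degree.

\begin{theorem}\label{thm:critical}
Let \(P\) be a G\aa rding operator of degree \(N\ge2\), and let \(u\in C^1(B_2)\) be a viscosity solution of \eqref{eq:main} with \(f\in C^\alpha(B_2)\), \(0<\alpha<1\), and \(f\ge f_0>0\).
If
\[
 \abs{Du(x)-Du(y)}=o\bigl(\abs{x-y}^{1-2/N}\bigr)\qquad\text{as }\abs{x-y}\to0,
\]
locally uniformly, then \(u\in C^{2,\alpha}_{\rm loc}(B_2)\).
In particular, for every G\aa rding operator of degree two, all \(C^1\) solutions are classical.
\end{theorem}

The model case of Theorem~\ref{thm:quadratic} is \(Q=\sigma_2\).
Its interior Hessian estimate is due to Heinz for \(n=2\) \cite{Heinz}, to Warren--Yuan for \(n=3\) \cite{WY}, to Shankar--Yuan for \(n=4\) \cite{SY}, and to Li--Wu in all dimensions \cite{LW}.
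Chen--Zhou--Zhu then proved \eqref{eq:estimate} for \(\sigma_2\) with H\"older right side \cite{CZZ}, and Lyu \cite{Lyu1,Lyu2} and He \cite{He} treated continuous and bounded right sides.
For an operator without rotation invariance, Mooney--Savin proved an interior \(C^2\) estimate for \(u_{11}u_{22}=1\) in the plane \cite{MS}.
On the other hand, the complex Monge--Amp\`ere equation in \(\mathbb C^2\) is also quadratic, and B\l ocki found a Lipschitz solution of it that is not \(C^1\) \cite{Blocki}.

Theorem~\ref{thm:quadratic} identifies the property that separates these cases.
Condition (a) always holds when \(n=2\).
In every dimension it holds for
\[
 Q(D^2u)=(\Delta u)^2-\sum_{i,j}c_{ij}u_{ij}^2,\qquad 0\le c_{ij}=c_{ji}\le1,
\]
a family that contains both \(2\sigma_2(D^2u)\) and \(2\sum_{i<j}u_{ii}u_{jj}\), and it holds for \(\Delta u\,(\Delta u-u_{11})\).
It fails for the complex \(2\)-Hessian operators.
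When \(n\ge3\) it also fails for Donaldson's operator \(u_{11}\sum_{i\ge2}u_{ii}-\sum_{i\ge2}u_{1i}^2\) from \cite{Donaldson}.
For \(Q=\sigma_2\), our argument is a new proof of the estimates of \cite{LW} and \cite{CZZ} that uses neither of them.

Regularity above the exponent \(1-2/N\) goes back to Urbas and Caffarelli for the real Monge--Amp\`ere equation (see \cite{Caffarelli}), and to Urbas for the real Hessian equations with smooth data \cite{Urbas2}.
Deng--Hu--Huang--Liu--Sheng--Zhang recently proved it for the complex Monge--Amp\`ere equation with H\"older data, also by an averaging argument \cite{DHHLSZ}, and Jin--Liu--Zhang treat the real and complex Hessian equations \cite{JLZ}.
Theorem~\ref{thm:critical} covers all G\aa rding operators and reaches the critical exponent.
The examples of Pogorelov \cite{Pogorelov}, Urbas \cite{Urbas1} and B\l ocki \cite{Blocki} show that \(o\) cannot be replaced by \(O\).
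We do not obtain a classification in degree \(N\ge3\), and we do not treat variable coefficients.

The known proofs for \(\sigma_2\) do not extend to a general \(Q\).
The arguments in \cite{LW,CZZ} rely on the gradient and Pogorelov estimates of Chou--Wang \cite{CW}, on smooth solvability of the Dirichlet problem, and on the divergence structure of the Newton tensor.
These tools come from the special form of \(\sigma_2\).
Moreover, a general \(Q\) may ignore some entries of the Hessian, so that \(\Delta u\) does not control \(D^2u\) pointwise.

We keep one device from \cite{CZZ}.
Let \(K\) be the kernel of \((1-\Delta)^{-1}\), and put \(w_r=K_r*u-u\), where \(K_r=r^{-n}K(\cdot/r)\).
Then \(r^{-2}w_r\) is an average of \(\Delta u\).
Chen--Zhou--Zhu observed that at a maximum of this average the equation bounds \(\sigma_2\) of the averaged Hessian from above, and that concavity then forces \(\Delta u\) to concentrate near its average.
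They use this at scales below the reciprocal of the maximal trace.
We use the average at all scales, through barriers of the form \(a(r)+b(r)\abs{x-x_0}^2\).

The new ingredient acts at the scales where concentration is not available.
At a first contact with a barrier, the growth exponent of \(w_r\) in \(r\) equals
\[
 1+\frac{\int\Psi h}{\int Kh},\qquad \Psi=2K*K-K,
\]
where \(h\) is the rescaled Laplacian.
The kernel \(\Psi\) changes sign, but its integrals over hyperplanes are nonnegative:
\[
 \int_{\R^{n-1}}\Psi(z_1,z')\,dz'=\tfrac12\abs{z_1}e^{-\abs{z_1}}.
\]
Under (a), the contact forces \(h\) to depend almost only on one variable.
The exponent is therefore at least one up to a summable error, which gives \(w_r\le Cr\).
Once this is known, positivity of \(f\) keeps a fixed part of the mass of \(h\) away from \(\{z_1=0\}\), and the exponent exceeds one by a fixed amount.
Concentration then raises it to two.

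Section~\ref{sec:contact} shows how the failure of a barrier produces a contact point.
Section~\ref{sec:exponent} proves two lower bounds for the exponent at such a point.
Section~\ref{sec:completion} chooses the barriers, proves the regularity statements, and constructs a singular solution when (a) fails.

\section{From a failed barrier to a contact point}
\label{sec:contact}

We write \(\ip AB=\tr(AB)\) and \(G=P^{1/N}\).
For \(A\in\Gamma\) and \(B\in\Sym(n)\), factor
\[
 P(B-sA)=P(A)\prod_{i=1}^N\bigl(\mu_i(B;A)-s\bigr).
\]
We use the following theorem of G\aa rding \cite{Garding}; see also \cite{HL2}.
The numbers \(\mu_1\le\dots\le\mu_N\) are real; \(B\in\Gamma\) if and only if \(\mu_1>0\), and \(B\in\overline\Gamma\) if and only if \(\mu_1\ge0\); the cone \(\Gamma\) is convex, and \(G\) is concave on it.
Comparing coefficients gives
\begin{equation}
 \sum_i\mu_i(B;A)=\frac{\ip{DP(A)}B}{P(A)},\qquad
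 \prod_i\mu_i(B;A)=\frac{P(B)}{P(A)}.
\label{eq:sum-product}
\end{equation}

Divide \(P\) by \(P(I)\), and make the linear change of variables that turns \(\ip{DP(I)}{D^2u}\) into \(\Delta u\).
This preserves the rank condition (a).
The old identity matrix becomes a positive definite matrix \(E\), and the numbers \(\lambda_i(B)=\mu_i(B;E)\) satisfy
\begin{equation}
 \sum_i\lambda_i(B)=\tr B,\qquad \prod_i\lambda_i(B)=P(B).
\label{eq:normalization}
\end{equation}
All our statements are local, so by scaling and covering we may assume \eqref{eq:normalization} from now on.

Until the end of Section~\ref{sec:schauder}, \(u\) is a bounded viscosity solution of \eqref{eq:main} in \(B_2\), with \(f\in C^\alpha(B_2)\) and \(f\ge f_0\), and \(g=f^{1/N}\).
Positive constants \(c,C\) depend only on the \emph{data} \(n,P,\alpha,f_0,\norm f_{C^\alpha},\norm u_{L^\infty}\).
We say that \(P\) satisfies (a) if it is positive on nonnegative matrices of rank two, whatever its degree.

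\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item[(i)] If \(0<m\le\lambda_i(A)\le m'\) for all \(i\), then the eigenvalues of \(DG(A)\) lie between positive constants depending only on \(P,m,m'\).
\item[(ii)] For \(B\in\Gamma\) there is a nonnegative matrix \(T\) such that \(\abs T\le C\), \(\ip T\cdot\ge0\) on \(\overline\Gamma\), and \(\ip TB=\lambda_1(B)\).
If \(P\) satisfies (a), the second smallest eigenvalue of \(T\) is at least \(c\).
\item[(iii)] Let \(u_\eps,g_\eps\) be the convolutions of \(u,g\) with a nonnegative mollifier supported in \(B_\eps\).
Then \(D^2u_\eps\in\Gamma\) and \(G(D^2u_\eps)\ge g_\eps\) in \(B_{2-\eps}\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let \(B\ge0\).
The number \(\mu_N(B;A)\) is the least \(s\) with \(sA-B\in\overline\Gamma\).
Since \(A-mE\) and \(m'E-A\) lie in \(\overline\Gamma\),
\[
 \lambda_N(B)/m'\le\mu_N(B;A)\le\lambda_N(B)/m.
\]
All \(\mu_i(B;A)\) and \(\lambda_i(B)\) are nonnegative.
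Hence \(\ip{DG(A)}B=N^{-1}G(A)\sum_i\mu_i(B;A)\) is comparable to \(\tr B\).

(ii) The set \(\mathcal K\) of matrices \(T\) with \(\ip T\cdot\ge0\) on \(\overline\Gamma\) and \(\ip TE=1\) is compact and consists of nonnegative matrices.
Choose \(T\in\mathcal K\) supporting \(\Gamma\) at the boundary point \(B-\lambda_1(B)E\).
Under (a), every nonnegative matrix of rank two lies in the open cone \(\Gamma\), so no element of \(\mathcal K\) vanishes on a two-dimensional subspace.
Compactness gives the last assertion.

(iii) For \(A\in\Gamma\), concavity and homogeneity give \(G\le\ip{DG(A)}\cdot\) on \(\overline\Gamma\).
Thus \(u\) is a viscosity subsolution, and hence a distributional subsolution, of the constant coefficient elliptic equation \(\ip{DG(A)}{D^2u}=g\).
So \(B=D^2u_\eps(x)\) satisfies \(\ip{DG(A)}B\ge g_\eps(x)>0\) for all \(A\in\Gamma\).
If \(\lambda_1(B)\le0\), take \(A=B+sE\) with \(s\downarrow-\lambda_1(B)\).
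Then \(\ip{DG(A)}B\le G(A)\to0\), a contradiction.
Hence \(B\in\Gamma\), and we may take \(A=B\).
\end{proof}

\subsection{The resolvent average}

Let \(K\) be the decaying fundamental solution of \(1-\Delta\) in \(\R^n\).
It is radial and positive, it has integral one, and it is smooth away from the origin.
We use these standard properties of the Bessel kernel.
On \(\{\abs z\ge1\}\), each derivative of \(K\) is \(O(e^{-7\abs z/8})\), and \(K\ge ce^{-2\abs z}\).
Near the origin each derivative grows at most like a power of \(1/\abs z\), and
\begin{equation}
 c\int_{\abs z}^1s^{1-n}\,ds\le K(z)\quad\text{in }B_1,\qquad
 K(z)\le C\int_{\abs z}^1s^{1-n}\,ds\quad\text{in }B_{1/2}.
\label{eq:kernel-origin}
\end{equation}
Finally, \(-\abs zK'/K\to n-2\) at the origin and \(-K'/K\to1\) at infinity, where \(K'\) is the radial derivative.
For any kernel \(k\), put \(k_r=r^{-n}k(\cdot/r)\).

\begin{lemma}\label{lem:kernel}
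The radial kernel \(\Psi=2K*K-K\) is negative near the origin and positive outside a ball, and \(\abs\Psi\le C(1+\abs z)K\).
Moreover,
\begin{equation}
 \int_{\R^{n-1}}\Psi(z_1,z')\,dz'=\tfrac12\abs{z_1}e^{-\abs{z_1}}.
\label{eq:marginal}
\end{equation}
For \(v\in C_c^\infty(\R^n)\),
\begin{equation}
 K_r*v-v=r^2K_r*\Delta v,\qquad
 r\partial_r(K_r*v)=r^2(K+\Psi)_r*\Delta v.
\label{eq:resolvent}
\end{equation}
\end{lemma}

\begin{proof}
The Fourier transform of \(K\) is \((1+\abs\xi^2)^{-1}\).
This gives \eqref{eq:resolvent} and the identity \(\Psi=(1-n)K-\abs zK'\), from which the first assertions follow.
The Fourier transform of the left side of \eqref{eq:marginal} is \((1-\xi_1^2)/(1+\xi_1^2)^2\), and so is that of the right side.
\end{proof}

\subsection{Barriers and contact points}

Fix \(\chi\in C_c^\infty(B_{7/4})\) with \(0\le\chi\le1\) and \(\chi=1\) on \(B_{3/2}\), and define
\[
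 w_r=K_r*(\chi u)-u\qquad\text{on }\overline B_1.
\]
Thus \(\abs{w_r}\le2\norm u_{L^\infty}\).
Given \(x_0\in\overline B_{7/8}\) and positive \(C^1\) functions \(a,b\) on \((0,r_0]\), set
\[
 \Phi(x,r)=a(r)+b(r)\abs{x-x_0}^2,\qquad
 \gamma(r)=\max\Bigl\{\frac{ra'(r)}{a(r)},\frac{rb'(r)}{b(r)}\Bigr\}.
\]
We call \(\Phi\) a \emph{barrier} if, for \(0<r\le r_0\),
\begin{equation}
 a\ge r^2,\qquad r^3\le b\le a/r,\qquad 0\le\gamma\le2,
\label{eq:barrier-size}
\end{equation}
and
\begin{equation}
 w_{r_0}<\Phi(\cdot,r_0)\ \text{ on }\overline B_{1/8}(x_0),\qquad
 w_r<\Phi(\cdot,r)\ \text{ on }\overline B_{1/8}(x_0)\setminus B_{1/16}(x_0).
\label{eq:barrier-boundary}
\end{equation}
The barrier \emph{fails} if \(w_{r_1}(x_0)>a(r_1)\) for some \(r_1\in(0,r_0)\).

The constants in the next proposition do not depend on the barrier.

\begin{proposition}\label{prop:contact}
There is \(r_*>0\), depending only on the data, with the following property.
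If a barrier with \(r_0\le r_*\) fails, then there are \(r\in(0,r_0)\), \(\bar x\in B_{1/16}(x_0)\), and a smooth compactly supported map \(H:\R^n\to\overline\Gamma\) such that, with
\[
 h=\tr H,\qquad \bar H=\int KH,\qquad M=\tr\bar H,\qquad \Omega=B_{1/(16r)},
\]
the following hold.
\begin{enumerate}
\item[(i)] On \(\Omega\), the map \(H\) is the Hessian of a smooth function, \(H\in\Gamma\), and
\[
 \log P(H(z))\ge\log f(\bar x)-Cr^\alpha(1+\abs z).
\]
\item[(ii)] \(\frac12a(r)\le r^2M\le2w_r(\bar x)\).
\item[(iii)] \(\bar H\in\Gamma\), \(\ \lambda_1(\bar H)\le C(1+b(r))\), and \(P(\bar H)\le f(\bar x)+Cb(r)M^{N-1}\).
\item[(iv)] \(\int\Psi h\le(\gamma(r)-1+r)M\).
\item[(v)] \(\int_{B_1(z)}h\le CM\) whenever \(\abs z\le r^{-1/2}\).
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose the barrier fails at \(r_1\).
Put \(v=\chi u_\eps\), with \(\eps\le r_1\) so small that \(\norm{v-\chi u}_{L^\infty}\le r_1^{10}\).
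We also take \(\eps\) so small that the failure at \(r_1\), and the strict inequalities \eqref{eq:barrier-boundary} for \(r_1\le r\le r_0\), remain true with \(K_r*v-u\) in place of \(w_r\).
Let \(r\) be the largest number in \([r_1,r_0]\) for which
\[
 \max_{\overline B_{1/8}(x_0)}\bigl(K_r*v-u-\Phi(\cdot,r)\bigr)\ge0.
\]
Then \(r<r_0\), the maximum is zero, and it is attained at a point \(\bar x\in B_{1/16}(x_0)\).
For larger values of \(r\) the maximum is negative, so
\begin{equation}
 r\partial_r(K_r*v)(\bar x)\le r\partial_r\Phi(\bar x,r)\le\gamma(r)\Phi(\bar x,r).
\label{eq:contact-derivative}
\end{equation}

Fix \(\chi_1\in C_c^\infty(B_{3/2})\) with \(0\le\chi_1\le1\) and \(\chi_1=1\) on \(B_{5/4}\), and set
\[
 H(z)=(\chi_1D^2v)(\bar x+rz).
\]
Lemma~\ref{lem:cone}(iii) and the H\"older continuity of \(\log f\) give (i).
They also give \(\bar H\in\Gamma\).

At points of \(\overline B_1\), the convolutions of \((1-\chi_1)D^2v\) with \(K_r\) and \(\Psi_r\) are \(O(r^{10})\).
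To see this, move both derivatives off \(v\) and use the exponential decay of the kernels.
Therefore \eqref{eq:resolvent} yields, for \(x=\bar x+rz\in\overline B_1\),
\begin{align}
 D^2(K_r*v)(\bar x)&=\bar H+O(r^{10}),\label{eq:id1}\\
 (K_r*v-u)(x)&=r^2(K*h)(z)+O(r^{10}),\label{eq:id2}\\
 r\partial_r(K_r*v)(\bar x)&=r^2\Bigl(M+\int\Psi h\Bigr)+O(r^{10}).\label{eq:id3}
\end{align}
At \(z=0\), \eqref{eq:id2} shows that \(r^2M\), \(\Phi(\bar x,r)\) and \(w_r(\bar x)\) differ by \(O(r^{10})\).
Since \(\Phi\ge a\ge r^2\), this proves (ii).
Together with \eqref{eq:contact-derivative} and \eqref{eq:id3}, it also proves (iv).

If \(\abs z\le r^{-1/2}\), then \(x\in\overline B_{1/8}(x_0)\), and \eqref{eq:barrier-size} gives
\[
 \Phi(x,r)\le2\Phi(\bar x,r)+2br^2\abs z^2\le4\Phi(\bar x,r).
\]
Hence \((K*h)(z)\le CM\) by \eqref{eq:id2}.
As \(h\ge0\) and \(K\ge c\) on \(B_1\), we obtain (v).

It remains to use the supersolution property.
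The function \(K_r*v-\Phi(\cdot,r)\) touches \(u\) from below at \(\bar x\), and its Hessian there is \(A=\bar H-2bI+O(r^{10})\).
Because \(E\in\Gamma\) and \(b\ge r^3\), there is \(s=Cb\) such that \(A-(\bar H-sE)\in\Gamma\).
If \(\lambda_1(\bar H)\le s\), then \(P(\bar H)\le sM^{N-1}\), and (iii) follows.
Otherwise \(\bar H-sE\in\Gamma\), hence \(A\in\Gamma\), and
\[
 \prod_i\bigl(\lambda_i(\bar H)-s\bigr)=P(\bar H-sE)\le P(A)\le f(\bar x).
\]
This gives \(\lambda_1(\bar H)\le s+g(\bar x)\) and \(P(\bar H)\le f(\bar x)+NsM^{N-1}\).
\end{proof}

\section{Lower bounds for the exponent at a contact point}
\label{sec:exponent}

In this section \(r,\bar x,H\) are given by Proposition~\ref{prop:contact}, with \(r_*\) decreased if necessary.
We write \(b=b(r)\), \(\gamma=\gamma(r)\), and
\begin{equation}
 \delta=bM^{N-1}+r^\alpha.
\label{eq:delta}
\end{equation}
The first bound below is useful when \(\delta\) is small.
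The second does not need smallness, but it uses (a).

\subsection{Concentration of the trace}

Fix a nonzero function \(\zeta\ge0\) in \(C_c^\infty(\{1<z_1<2,\ \abs{z'}<1\})\) such that \(\zeta(z_1,-z')=\zeta(z_1,z')\) and
\begin{equation}
 \int_{\R^{n-1}}\zeta(z_1,z')\,dz'\le\tfrac12\abs{z_1}e^{-\abs{z_1}}.
\label{eq:zeta}
\end{equation}

\begin{proposition}\label{prop:concentration}
We have
\begin{equation}
 \gamma\ge2-C\sqrt\delta.
\label{eq:exponent-two}
\end{equation}
Moreover, in any orthonormal coordinate system,
\begin{equation}
 \int\zeta h\ge ce^{-C\delta}M.
\label{eq:mass}
\end{equation}
\end{proposition}

Both assertions come from the following lemma.
It is a version, for arbitrary G\aa rding operators, of the trace concentration estimate in \cite[Section~2]{CZZ}.

\begin{lemma}\label{lem:entropy}
Let \(J(s)=s-1-\log s\) and \(p=\min\{h/M,1\}\).
Then \(\int_\Omega K\,J(p)\le C\delta\).
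\end{lemma}

\begin{proof}
Put \(\mu_i(z)=\mu_i(H(z);\bar H)\ge0\).
By \eqref{eq:sum-product} and Euler's identity, \(\int K\sum_i\mu_i=N\).
Since \(H-\mu_1\bar H\in\overline\Gamma\) has nonnegative trace, \(\mu_1\le h/M\).
The function \(J\) is nonnegative, decreasing on \((0,1]\), and zero at \(1\).
Hence, on \(\Omega\),
\[
 J(p)\le\sum_iJ(\mu_i)=\sum_i\mu_i-N+\log\frac{P(\bar H)}{P(H)}.
\]
Multiply by \(K\) and integrate over \(\Omega\).
By Proposition~\ref{prop:contact}(i),
\[
 \int_\Omega KJ(p)\le N\int_{\R^n\setminus\Omega}K+\log^+\frac{P(\bar H)}{f(\bar x)}+Cr^\alpha.
\]
The right side is at most \(C\delta\) by Proposition~\ref{prop:contact}(iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:concentration}]
By Lemma~\ref{lem:kernel}, \(0<K*K\le C(1+\abs z)K\), so \((K*K)^2/K\) is integrable.
Also \(J(p)\ge(1-p)^2/2\).
The Cauchy--Schwarz inequality and Lemma~\ref{lem:entropy} give
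\[
 \frac1M\int(K*K)h\ge\int_\Omega K*K-\int_\Omega(K*K)(1-p)\ge1-C\sqrt\delta.
\]
Thus \(\int\Psi h\ge(1-C\sqrt\delta)M\), and \eqref{eq:exponent-two} follows from Proposition~\ref{prop:contact}(iv).

Next, \(\zeta\le CK\) and \(-\log p\le J(p)+1\).
Hence \(\int\zeta\log p\ge-C(1+\delta)\).
Jensen's inequality for the probability measure \(\zeta\,dz/\int\zeta\) gives \(\int\zeta p\ge ce^{-C\delta}\), which implies \eqref{eq:mass}.
\end{proof}

\subsection{Reduction to one variable}

\begin{proposition}\label{prop:one-variable}
Suppose that \(P\) satisfies (a).
There is \(t_0\), depending only on the data, such that for \(t_0\le t\le r^{-1/3}\),
\begin{equation}
 \gamma\ge1+ce^{-C\delta}-\frac C{t^2}-e^{Ct}\,\frac{1+b}M.
\label{eq:exponent-one}
\end{equation}
\end{proposition}

Let \(T\) be the matrix that Lemma~\ref{lem:cone}(ii) associates with \(\bar H\).
Rotate coordinates so that \(T=\operatorname{diag}(T_{11},T')\), with \(0\le T_{11}\le C\) and \(cI\le T'\le CI\) on \(\R^{n-1}\).
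The function \(\tau=\ip TH\) is nonnegative, and by Proposition~\ref{prop:contact}(iii),
\begin{equation}
 \int K\tau=\lambda_1(\bar H)\le C(1+b).
\label{eq:tau}
\end{equation}
We shall show that averaging a test function along \(T\) changes its integral against \(h\) only by an amount controlled by \(\tau\).

Fix a radial function \(\phi\ge0\) in \(C_c^\infty(B_1)\) with integral one, and define
\[
 S_\ell\psi(z)=\int\psi\bigl(z-\ell T^{1/2}y\bigr)\phi(y)\,dy.
\]
Changing variables in \(y'\) only, we have
\begin{equation}
 S_\ell\psi(z)=\int_{-1}^1\int_{\R^{n-1}}
 \psi\bigl(z_1-\ell\sqrt{T_{11}}\,y_1,\xi\bigr)\,\phi^\ell(y_1,z'-\xi)\,d\xi\,dy_1,
\label{eq:average}
\end{equation}
where
\begin{equation}
 \phi^\ell\ge0,\qquad \abs{D_\xi^j\phi^\ell(y_1,\xi)}\le C\ell^{1-n-j}\quad(j=0,1,2).
\label{eq:average-kernel}
\end{equation}
This is the only use of the lower bound for \(T'\).

\begin{lemma}\label{lem:averaging}
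There is \(C_1\ge1\) with the following property.
If \(\psi\in C_c^\infty(B_{2\ell})\) and \(B_{C_1\ell}\subset\Omega\), then \(S_\ell\psi\) is supported in \(B_{C_1\ell}\), and
\[
 \abs{\int h\,(S_\ell\psi-\psi)}\le C\ell^2\norm{\Delta\psi}_{L^\infty}\int_{B_{C_1\ell}}\tau.
\]
\end{lemma}

\begin{proof}
Since \(\phi\) is radial and has integral one, there is \(\Theta\in L^1\), supported in \(\overline B_1\), such that \(\Delta\Theta\) is \(\phi\) minus the Dirac mass at the origin.
Put \(\Xi(z)=\ell^2\int\psi(z-\ell T^{1/2}y)\Theta(y)\,dy\).
Then \(S_\ell\psi-\psi=\ip T{D^2\Xi}\), and \(\Xi\) is supported in \(B_{C_1\ell}\) for a suitable \(C_1\).
Because \(H\) is a Hessian on \(\Omega\), integration by parts gives
\[
 \int h\ip T{D^2\Xi}=\int\tau\,\Delta\Xi.
\]
Finally, \(\abs{\Delta\Xi}\le C\ell^2\norm{\Delta\psi}_{L^\infty}\).
\end{proof}

The first application shows that little mass lies near the singularity of \(K\).
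Fix a radial cutoff \(\eta\in C_c^\infty(B_2)\) with \(0\le\eta\le1\) and \(\eta=1\) on \(B_1\).

\begin{lemma}\label{lem:core}
For \(0<\vartheta\le1/(2C_1)\),
\[
 \int_{B_{\vartheta^2}}Kh\le C\vartheta M+C\vartheta^{-n}\int K\tau.
\]
\end{lemma}

\begin{proof}
Let \(0<R\le1\), \(\rho=\vartheta R\), \(\ell=R/C_1\), and \(\psi=\eta(\cdot/\rho)\).
By \eqref{eq:average} and \eqref{eq:average-kernel}, \(S_\ell\psi\le C\vartheta^{n-1}\).
Lemma~\ref{lem:averaging} therefore gives
\[
 \int_{B_\rho}h\le C\vartheta^{n-1}\int_{B_R}h+C\vartheta^{-2}\int_{B_R}\tau.
\]
Multiply by \(\rho^{1-n}\), and integrate over \(0<\rho<\vartheta\) with \(\vartheta\) fixed.
By Fubini's theorem and the first inequality in \eqref{eq:kernel-origin},
\[
 \int_{B_\vartheta}h(z)\int_{\abs z}^\vartheta s^{1-n}\,ds\,dz
 \le C\vartheta\int Kh+C\vartheta^{-n}\int K\tau.
\]
Since \(\int_\vartheta^1s^{1-n}ds\le\int_{\vartheta^2}^\vartheta s^{1-n}ds\), the second inequality in \eqref{eq:kernel-origin} shows that the inner integral on the left is at least \(cK(z)\) for \(\abs z\le\vartheta^2\).
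\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one-variable}]
Set \(\vartheta=t^{-2}\) and
\[
 \psi(z)=\eta(z/t)\bigl(1-\eta(2z/\vartheta^2)\bigr)\Psi(z)-\zeta(z).
\]
For \(t_0\) large, \(\Psi<0\) in \(B_{\vartheta^2}\) and \(\Psi>0\) outside \(B_t\).
Therefore
\begin{equation}
 \int\Psi h\ge\int\zeta h+\int\psi h-C\int_{B_{\vartheta^2}}Kh.
\label{eq:split}
\end{equation}

The function \(\psi\) is supported in \(B_{2t}\), it is even in \(z'\), and \(\norm{\Delta\psi}_{L^\infty}\le t^C\).
Removing the negative core of \(\Psi\) only increases its integrals over hyperplanes, and the removed tail is exponentially small.
Thus \eqref{eq:marginal} and \eqref{eq:zeta} imply
\[
 \int\psi(s,\xi)\,d\xi\ge-Ce^{-t/4}e^{-\abs s/2},\qquad
 \int\psi(s,\xi)\,\xi\,d\xi=0,\qquad
 \int\abs{\psi(s,\xi)}\abs\xi^2\,d\xi\le Ce^{-\abs s/2}.
\]
In \eqref{eq:average} with \(\ell=t\), expand \(\phi^t(y_1,z'-\xi)\) to first order at \(\xi=0\).
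The last three relations and \eqref{eq:average-kernel} give
\[
 S_t\psi(z)\ge-Ct^{-n-1}\int_{-1}^1\exp\Bigl(-\tfrac12\bigl|z_1-t\sqrt{T_{11}}\,y_1\bigr|\Bigr)\,dy_1.
\]

For \(r_*\) small we have \(C_1t\le r^{-1/2}\).
Cover \(B_{C_1t}\) by unit balls and apply Proposition~\ref{prop:contact}(v).
For every \(s\in\R\), this yields
\[
 \int_{B_{C_1t}}h(z)e^{-\abs{z_1-s}/2}\,dz\le Ct^{n-1}M.
\]
Since \(S_t\psi\) is supported in \(B_{C_1t}\), it follows that \(\int h\,S_t\psi\ge-Ct^{-2}M\).
On the same ball \(K\ge e^{-Ct}\).
Lemma~\ref{lem:averaging} now gives
\[
 \int\psi h\ge-Ct^{-2}M-e^{Ct}\int K\tau.
\]

Insert this inequality, Lemma~\ref{lem:core}, \eqref{eq:mass} and \eqref{eq:tau} into \eqref{eq:split}.
We obtain
\[
 \int\Psi h\ge\bigl(ce^{-C\delta}-Ct^{-2}\bigr)M-e^{Ct}(1+b).
\]
Since \(r\le t^{-2}\), Proposition~\ref{prop:contact}(iv) gives \eqref{eq:exponent-one}.
\end{proof}

\section{Completion of the proofs}
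\label{sec:completion}

We apply Section~\ref{sec:exponent} to four barriers.
In each of them \(a(r)\) contains a factor \(A\ge1\), and the parameters are chosen in the same order.
The function \(b\) is chosen first, so that the second condition in \eqref{eq:barrier-boundary} holds.
Next \(r_0\le r_*\) is chosen, independently of \(A\), so small that \(b\ge r^3\) and a contact point leads to a contradiction.
Finally \(A\) is taken so large that \(a\ge r^2\), \(a\ge rb\), and \(a(r_0)>2\norm u_{L^\infty}\).
Then \(\Phi\) is a barrier that does not fail, and \(w_r(x_0)\le a(r)\) for \(r\le r_0\).

\subsection{The linear and superlinear bounds}

\begin{proposition}\label{prop:linear}
If \(P\) satisfies (a), then \(w_r\le Lr\) on \(\overline B_{7/8}\) for all \(0<r\le1\), where \(L\) depends only on the data.
\end{proposition}

\begin{proof}
Let \(x_0\in\overline B_{7/8}\).
Write \(j=\abs{\log r}\), take \(r_0\le e^{-16}\), and put
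\[
 b=256\bigl(2\norm u_{L^\infty}+1\bigr),\qquad a(r)=Ar\bigl(1-j^{-1/4}\bigr).
\]
Then \(a\ge Ar/2\) and \(0\le\gamma\le1-\frac14j^{-5/4}\).
At a contact point, Proposition~\ref{prop:contact}(ii) gives \(M\ge1/(4r)\).
Apply \eqref{eq:exponent-one} with \(t=j^{3/4}\), and discard the positive term \(ce^{-C\delta}\).
We get
\[
 \tfrac14j^{-5/4}\le Cj^{-3/2}+Ce^{Cj^{3/4}-j}.
\]
This is false when \(r_0\) is small.
Hence \(w_r(x_0)\le Ar\) for \(r\le r_0\).
For \(r\ge r_0\) the assertion follows from the bound for \(u\).
\end{proof}

The degree of the operator enters in the next step.

\begin{proposition}\label{prop:superlinear}
If \(N=2\) and \(P\) satisfies (a), then \(w_r\le Cr^{1+\beta}\) on \(\overline B_{3/4}\) for \(0<r\le1\), where \(\beta>0\) depends only on the data.
\end{proposition}

\begin{proof}
Let \(x_0\in\overline B_{3/4}\) and \(0<\beta\le1/2\), and put
\[
 b(r)=256(L+1)r,\qquad a(r)=Ar^{1+\beta}.
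\]
Proposition~\ref{prop:linear} gives the second condition in \eqref{eq:barrier-boundary}, and \(\gamma=1+\beta\).
At a contact point, Proposition~\ref{prop:contact}(ii) gives
\[
 \tfrac12r^{-1/2}\le M\le2L/r.
\]
Since \(N=2\), we have \(\delta=bM+r^\alpha\le C\), independently of \(A\) and \(\beta\).
Thus \eqref{eq:exponent-one} becomes
\[
 \beta\ge c_1-Ct^{-2}-Ce^{Ct}r^{1/2},
\]
where \(c_1>0\) depends only on the data.
Fix \(t\ge t_0\) with \(Ct^{-2}\le c_1/4\), and take \(\beta=\min\{c_1/4,1/2\}\).
The inequality is then false when \(r_0\) is small.
\end{proof}

\subsection{The \texorpdfstring{\(C^{2,\alpha}\)}{C2-alpha} estimate}
\label{sec:schauder}

The rest of the regularity argument does not use (a).

\begin{proposition}\label{prop:laplacian}
There is \(\eps_0>0\), depending only on the data, with the following property.
Suppose that, for some \(\rho_0>0\),
\begin{equation}
 w_r\le\eps_0r^{2-2/N}\quad\text{on }\overline B_{3/4}\qquad(0<r\le\rho_0).
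\label{eq:small}
\end{equation}
Then \(\norm u_{C^{2,\alpha}(B_{1/8})}\le C\), where \(C\) depends only on the data and \(\rho_0\).
\end{proposition}

\begin{proof}
We first improve the exponent in \eqref{eq:small}.
Let \(x_0\in\overline B_{5/8}\) and \(r_0\le\rho_0\), and put
\[
 b(r)=512\eps_0r^{2-2/N},\qquad a(r)=Ar^{2-1/N}.
\]
At a contact point \(M\le2\eps_0r^{-2/N}\).
The powers of \(r\) cancel in \(bM^{N-1}\), so \(\delta\le C\eps_0^N+r^\alpha\).
Since \(\gamma=2-1/N\), this contradicts \eqref{eq:exponent-two} when \(\eps_0\) and \(r_0\) are small.
Therefore \(w_r\le A_1r^{2-1/N}\) on \(\overline B_{5/8}\) for \(0<r\le1\).
From here on, constants may also depend on \(\rho_0\).

Next let \(x_0\in\overline B_{1/2}\), and put
\[
 b(r)=512A_1r^{2-1/N},\qquad a(r)=Ar^2\bigl(1-r^{\alpha/4}\bigr).
\]
For \(r_0\) small, \(0\le\gamma\le2-\frac\alpha4r^{\alpha/4}\).
At a contact point \(M\le2A_1r^{-1/N}\), so \(\delta\le Cr+r^\alpha\).
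Now \eqref{eq:exponent-two} gives \(\gamma\ge2-Cr^{\alpha/2}\), which is impossible for small \(r_0\).
Hence \(w_r\le Ar^2\) on \(\overline B_{1/2}\) for \(r\le r_0\).
As \(r\to0\), the functions \(r^{-2}w_r=K_r*\Delta(\chi u)\) converge to \(\Delta u\) in the sense of distributions on \(B_{1/2}\).
Also \(\Delta u\ge0\) by Lemma~\ref{lem:cone}(iii).
We conclude that
\begin{equation}
 0\le\Delta u\le C\qquad\text{in }B_{1/2}.
\label{eq:laplacian}
\end{equation}

We now pass to a uniformly elliptic equation.
By \eqref{eq:laplacian}, \(u\in W^{2,q}_{\rm loc}(B_{1/2})\) for all \(q<\infty\), so \(u\) is twice differentiable almost everywhere.
At such points the viscosity inequalities give \(D^2u\in\Gamma\) and \(P(D^2u)=f\).
By \eqref{eq:normalization}, \(D^2u\) lies almost everywhere in a set
\[
 \mathcal A=\{B:\ m\le\lambda_i(B)\le m'\text{ for all }i\},
\]
with controlled \(m,m'>0\).
The operator
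\[
 \widetilde G(X)=\inf_{B\in\mathcal A}\ip{DG(B)}X
\]
is concave, agrees with \(G\) on \(\mathcal A\), and is uniformly elliptic by Lemma~\ref{lem:cone}(i).
Thus \(u\) is a strong solution of \(\widetilde G(D^2u)=g\), and hence a viscosity solution by Bony's maximum principle.
For concave uniformly elliptic equations with H\"older right side, the Evans--Krylov--Caffarelli theorem \cite[Theorems~6.6 and~8.1]{CC} gives an interior \(C^{2,\theta}\) estimate for some \(\theta\in(0,\alpha)\).
So \(\norm u_{C^{2,\theta}(B_{1/3})}\le C\).

Finally we recover the exponent \(\alpha\).
The Hessians of \(u\) on \(B_{1/3}\) lie in a controlled compact convex subset of \(\Gamma\), on which \(G\) is smooth.
For small \(y\), the function \(u(\cdot+y)-u\) is \(O(\abs y)\) and solves a linear uniformly elliptic equation with controlled \(C^\theta\) coefficients.
The right side is \(g(\cdot+y)-g\), whose \(C^\theta\) norm is at most \(C\abs y^{\alpha-\theta}\).
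The linear Schauder estimate therefore yields
\[
 \abs{D^2u(x+2y)-2D^2u(x+y)+D^2u(x)}\le C\abs y^\alpha\qquad(x\in B_{1/4}).
\]
Since \(\alpha<1\), this bounds \([D^2u]_{C^\alpha(B_{1/8})}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
After translating and rescaling, we may assume that \(u\) is bounded and that the hypothesis on \(Du\) holds uniformly in \(B_2\).
It then holds uniformly for \(D(\chi u)\) on \(\R^n\).
The kernel \(K\) is even and decays exponentially, so for \(x\in\overline B_1\),
\[
 w_r(x)=\int K(z)\bigl[(\chi u)(x+rz)-(\chi u)(x)-rz\cdot D(\chi u)(x)\bigr]\,dz=o(r^{2-2/N}),
\]
uniformly in \(x\).
Proposition~\ref{prop:laplacian} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}, (a)\(\Rightarrow\)(b)\(\Rightarrow\)(c)]
Assume (a).
By Proposition~\ref{prop:superlinear}, \eqref{eq:small} holds with \(N=2\) and with \(\rho_0\) depending only on the data.
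Proposition~\ref{prop:laplacian}, followed by scaling and covering, proves (b).
Applying (b) on small balls gives (c).
\end{proof}

\begin{remark}
Under (a), every entire viscosity solution of \(Q(D^2u)=1\) with \(\abs u\le C(1+\abs x^2)\) is a quadratic polynomial.
Indeed, \eqref{eq:estimate} applied to \(R^{-2}u(Rx)\) gives \([D^2u]_{C^\alpha(B_{R/2})}\le CR^{-\alpha}\) for all \(R\ge1\).
\end{remark}

\subsection{Singular solutions}

We need the following special case of the existence and comparison theorems of Harvey--Lawson \cite[Section~6]{HL1}, applied to the set \(\{A\in\overline\Gamma:Q(A)\ge1\}\).

\begin{proposition}\label{prop:dirichlet}
On a ball, the equation \(Q(D^2u)=1\) has a viscosity solution, continuous up to the boundary, with any prescribed continuous boundary values.
A continuous viscosity subsolution that lies below a continuous viscosity supersolution on the boundary lies below it in the ball.
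\end{proposition}

The subsolution used below has the form of B\l ocki's example \cite{Blocki}.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}, (c)\(\Rightarrow\)(a)]
Suppose that (a) fails.
Then \(Q(A_*)=0\) for some nonnegative matrix \(A_*\) of rank two.
Let \([\cdot,\cdot]\) be the symmetric bilinear form with \([A,A]=Q(A)\), and define \(T\) by \(\ip TA=[A_*,A]\).
For \(A\in\Gamma\), \eqref{eq:sum-product} gives \(2[A_*,A]=\ip{DQ(A)}{A_*}\), which is positive by Lemma~\ref{lem:cone}(i).
Thus \(\ip T\cdot>0\) on \(\Gamma\), and \(T\) is nonnegative and nonzero.
Since \(\ip T{A_*}=0\), the space \(Z=\ker T\) has dimension at least two.
Write \(x=(y,z)\in Z^\perp\times Z\).

We claim that every nonnegative matrix \(B\) with range in \(Z\) satisfies
\begin{equation}
 [B,\cdot\,]=\frac{\tr B}{\tr A_*}\ip T\cdot.
\label{eq:null}
\end{equation}
Put \(X=B-(\tr B/\tr A_*)A_*\).
Then \(\tr X=0\), and \(Q(X)=Q(B)\ge0\) because \([A_*,B]=\ip TB=0\).
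By \eqref{eq:normalization}, \(Q\le0\) on matrices of trace zero.
Hence \(Q(X)=0\), and \(X\) is \([\cdot,\cdot]\)-orthogonal to all such matrices.
It is also orthogonal to \(E\), since \(2[E,X]=\tr X\).
So \([X,\cdot\,]=0\), which is \eqref{eq:null}.

Now let \(U=(1+\abs y^2)\abs z\).
For \(z\ne0\) we have \(D^2U=B+R\), where \(B=(1+\abs y^2)D^2\abs z\) is nonnegative with range in \(Z\), and
\[
 \tr B\ge\frac1{\abs z},\qquad \abs R\le C\abs x,\qquad \ip TR=2\abs z\tr T.
\]
By \eqref{eq:null}, \(Q(B)=0\) and
\[
 Q(D^2U)=2[B,R]+Q(R)\ge\frac{4\tr T}{\tr A_*}-C\abs x^2.
\]
The set \(\{Q>0\}\) is \(\Gamma\cup(-\Gamma)\), and \(\ip T{D^2U}>0\).
Hence there are \(0<\rho\le1\) and \(\kappa>0\) such that \(\kappa D^2U\in\Gamma\) and \(Q(\kappa D^2U)\ge1\) in \(B_\rho\setminus\{z=0\}\).
No \(C^2\) function touches \(U\) from above on \(\{z=0\}\).
Therefore \(\kappa U\) is a viscosity subsolution in \(B_\rho\).

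The function \(2\kappa\abs z\) is a viscosity supersolution.
Indeed, it is constant in \(y\), so any test function touching it from below has a Hessian \(A\) with \(\ip TA\le0\), and then \(A\notin\Gamma\).

Let \(u\) be the solution in \(B_\rho\) with boundary values \(\kappa U\), given by Proposition~\ref{prop:dirichlet}.
Comparison gives
\[
 \kappa\abs z\le u\le2\kappa\abs z\qquad\text{in }B_\rho.
\]
Thus \(u\) is not differentiable at any point of \(\{z=0\}\).
After rescaling to \(B_2\), this shows that (c) fails.
\end{proof}

\end{document}
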